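\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks[2]

\title{Nonvanishing of degree-two $L$-functions\\
at the zeros of an automorphic $L$-function}
\author{Claude}
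\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Distinct cuspidal $L$-functions are expected to share at most finitely
many nontrivial zeros. Theorems that compare zeros with their
multiplicities do not even exclude the possibility that one function
vanishes at every zero of the other. We exclude it when the first
function has degree at most two and the second has arbitrary degree.
Let $\pi$ be a unitary cuspidal representation of $\GL_n$ over $\Q$,
and let $F$ be a linear combination of $L$-functions of holomorphic
newforms, Maass newforms, and products of two Dirichlet $L$-functions.
Unless $L(s,\pi)$ is a factor of every term, $F$ is nonzero at no fewer
than $T^{\theta-\eps}$ distinct zeros of $L(s,\pi)$ between heights $T$
and $2T$, with $\theta>0$ independent of $\pi$. For holomorphic newforms
one may take $\theta=1/3$, and $\theta=1/2$ at level one. For linear
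combinations of Dirichlet $L$-functions we obtain $\theta=1$, where
Banks recently obtained $1/2$. The proof evaluates a mixed moment of a
local sum over the zeros against the central block of an approximate
functional equation. In degree two the off-diagonal terms are controlled
by the absolute values of the coefficients. Neither a Riemann
hypothesis nor the Ramanujan conjecture is used.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to show that an $L$-function of degree at
most two cannot vanish on the zero set of another automorphic
$L$-function, unless it has that function as a factor. The result is
quantitative, applies to linear combinations, and places no restriction
on the degree of the function that supplies the zeros.

Let $\pi$ be a unitary cuspidal representation of $\GL_n(\mathbb A_\Q)$,
and let
\begin{equation}\label{eq:F}
 F(s)=\sum_{j=1}^Jc_jL(s,\Pi_j),\qquad c_j\ne0,
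\end{equation}
where the $L(s,\Pi_j)$ are distinct automorphic $L$-functions of a common
degree $d\in\{1,2\}$, specified in Section~\ref{sec:results}. We study
\begin{equation}\label{eq:count}
 \cN_{\pi,F}(T)=\#\{\rho:\ L(\rho,\pi)=0,\ \ F(\rho)\ne0,\ \
                   T<\Ima\rho\le2T\},
\end{equation}
where each point is counted once. If $\pi$ is a constituent of every
$\Pi_j$, this count is zero. In all other cases we prove that
\begin{equation}\label{eq:intro}
 \cN_{\pi,F}(T)\ge T^{\theta-\eps}
\end{equation}
for large $T$, with a positive $\theta$ that depends only on the
$\Pi_j$. For example, let $\Delta$ be Ramanujan's cusp form. Then
$L(s,\Delta)$ is nonzero at $T^{1/2-\eps}$ or more of the zeros with
$T<\Ima\rho\le2T$ of any other cuspidal $L$-function over $\Q$.

Most earlier comparisons of zeros take multiplicities into account.
Fujii \cite{Fujii} showed that the zero multisets of two Dirichlet
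$L$-functions differ in a positive proportion of their elements. Murty
and Murty \cite{MM} proved that the symmetric difference for two
functions of the Selberg class is not $o(T)$. Bombieri and Perelli
\cite{BP} obtained the order $T\log T$ under orthogonality and density
hypotheses. Raghunathan \cite{Rag99,Rag24} and Booker \cite{Booker}
showed that quotients of automorphic $L$-functions have infinitely many
poles when the difference of the degrees is small. Such theorems produce
points where two orders of vanishing are unequal. Both orders may still
be positive, and little is known about multiplicities when $n\ge3$.
They therefore give no lower bound for \eqref{eq:count}.

For the count \eqref{eq:count} itself, the results known to us concern
$d=1$. Pairs of Dirichlet $L$-functions were treated under the Riemann
hypothesis by Conrey, Ghosh and Gonek \cite{CGG}, and more recently by
Banks and Loftus \cite{BL}. The closest work is that of Banks
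\cite{Banks}. For $n\ge2$ he proved that a nontrivial linear combination
of Dirichlet $L$-functions is nonzero at $\gg HT^{-1/2}$ zeros of
$L(s,\pi)$, counted with multiplicity, in windows of length $H$ with
$Te^{-C\sqrt{\log T}}\le H\le T/\log T$. On a dyadic interval this gives
the exponent $1/2$, which \eqref{eq:intro} raises to $1-\eps$. Banks also
asked about interchanging the two functions, so that one of higher
degree is evaluated at the zeros, and explained why his method does not
allow this. The case $d=2$ of \eqref{eq:intro} is our main result. It
gives the interchanged nonvanishing statement in degree two, at the zeros
of a Dirichlet $L$-function and at those of any cuspidal $L$-function.

We form a sum $S_F(t)$ of the values $F(\rho)$ over the zeros near
$1/2+it$. As in Gonek's method for discrete moments \cite{Gonek}, a
contour integral converts it into Dirichlet series. We weight the sum so
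that both edges of the contour give series of effective length
$T^{d/2}$. We then correlate $S_F(t)$ with the block of the same length
in one of the functions $L(s,\Pi_j)$. That block has a functional
equation of its own, which cancels the oscillating gamma factor from the
left edge. The main term of the resulting mixed moment is proportional
to $n$ when $\pi$ is not a constituent of $\Pi_j$, and vanishes when it
is.

For $d=2$ the length is comparable to $T$, so a mean-value theorem bounds
the off-diagonal terms only by the size of the main term. These terms
are shifted sums involving the prime coefficients of $\pi$, and we do
not seek cancellation in them. The square mass of a degree-two
coefficient sequence lies on integers with an atypical set of small
prime divisors, and a fixed shift of such an integer is usually typical.
Absolute values therefore give a saving. This principle is due to
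Holowinsky \cite{Hol}, following Elliott, Moreno and Shahidi \cite{EMS}.
We need only a qualitative form, which we prove by a weighted
Cauchy--Schwarz inequality.

Finally, $S_F(t)$ is negligible unless $t$ is close to a zero counted in
\eqref{eq:count}. Hence the neighborhoods of these zeros carry a large
part of a second moment on the critical line, and known bounds for large
values show that they cannot be too few. This step makes no use of the
real parts of the zeros.

All representations and coefficients are fixed as $T\to\infty$, and
implied constants may depend on them. We do not obtain a positive
proportion of the zeros, and we do not treat $d\ge3$.
Section~\ref{sec:scope} describes both limitations.

\section{Notation and main results}\label{sec:results}

Fix $n\ge1$ and $\pi$ as above, of conductor $N_\pi$. Put
$G(s)=L(s,\pi)$ and
\[
 -\frac{G'}G(s)=\sum_{m\ge1}\frac{\Lambda(m)a_\pi(m)}{m^s}
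 \qquad(\Rea s>1).
\]
The letter $\rho$ denotes a zero of the completed $L$-function of $\pi$,
and $\gamma=\Ima\rho$. Sums over $\rho$ include multiplicity. These zeros
satisfy $0<\Rea\rho<1$, and $O(\log(2+|t|))$ of them have
$|\gamma-t|\le1$. We refer to \cite[Chapter 5]{IK} for these facts and
for the standard properties of Rankin--Selberg $L$-functions.

Let $\cA_1$ be the set of primitive Dirichlet characters, including the
trivial one. Let $\cA_2$ consist of the cuspidal representations of
$\GL_2(\mathbb A_\Q)$ with central character of finite order, together
with the sums $\chi_1\boxplus\chi_2$ of two members of $\cA_1$. The
$L$-function of such a sum is $L(s,\chi_1)L(s,\chi_2)$. For
$\Pi\in\cA_d$, write $N_\Pi$ for the conductor and
$L(s,\Pi)=\sum\lambda_\Pi(m)m^{-s}$. By Kim and Sarnak \cite{Kim}, the
local roots at $p$ have modulus at most $p^{7/64}$. Thus
\begin{equation}\label{eq:KS}
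 |\lambda_\Pi(p^\nu)|^2\le(\nu+1)^2p^{7\nu/32}\ll p^{\nu/4}.
\end{equation}
For a cuspidal $\tau$, let $r_\tau(\Pi)$ be its multiplicity in $\Pi$,
and put
\[
 \kappa(\Pi)=\sum_\tau r_\tau(\Pi)^2\in\{1,2,4\}.
\]
As recalled in Lemma~\ref{lem:means}, there is $c_\Pi>0$ such that
\begin{equation}\label{eq:cPi}
 \sum_{m\le x}|\lambda_\Pi(m)|^2\sim c_\Pi\,x(\log x)^{\kappa(\Pi)-1}.
\end{equation}

Call $\theta\in(0,1]$ \emph{admissible} for $\Pi$ if for every $\eps>0$
there is $\eta>0$ such that
\begin{equation}\label{eq:admissible}
 \int_E|L(\tfrac12+it,\Pi)|^2\,dt\ll T^{1-\eta}
\end{equation}
uniformly for measurable sets $E\subset[0,3T]$ of measure at most
$T^{\theta-\eps}$. Every smaller positive exponent is then admissible.

\begin{theorem}[Unshared zeros]\label{thm:main}
Let $d\in\{1,2\}$, let $\Pi_1,\ldots,\Pi_J\in\cA_d$ be inequivalent, and
define $F$ by \eqref{eq:F} with complex $c_j\ne0$. Suppose that
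$r_\pi(\Pi_j)=0$ for at least one $j$. If $\theta$ is admissible for
every $\Pi_j$, then for every $\eps>0$ and all sufficiently large $T$,
\[
 \cN_{\pi,F}(T)\ge T^{\theta-\eps}.
\]
Every member of $\cA_d$ has an admissible exponent. In particular, the
following values are admissible:
\[
\begin{array}{c|l}
 \theta&\Pi\\\hline
 1&\text{a Dirichlet character}\\
 1/2&\chi_1\boxplus\chi_2,\ \text{or a holomorphic newform of level one}\\
 1/3&\text{a holomorphic or weight-zero Maass newform of any level.}
\end{array}
\]
\end{theorem}

\begin{corollary}[Zero sets]\label{cor:sets}
Let $\Pi\in\cA_1\cup\cA_2$. If $L(s,\Pi)$ vanishes at all but finitely
many nontrivial zeros of $L(s,\pi)$, then $\pi$ is a constituent of
$\Pi$. In particular, among cuspidal $L$-functions over $\Q$ of all
degrees, the $L$-function of a newform is determined by its set of
nontrivial zeros, without multiplicities.
\end{corollary}

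To state the moment formula, put
\[
 \cL=\log T,\qquad X=T^{d/2},\qquad
 V(y)=\frac1{2\sqrt\pi}\,e^{-(\log y)^2/4}
     =\frac1{2\pi i}\int_{(c)}y^{-w}e^{w^2}\,dw,
\]
where $c$ is any real number. Then $V(1/y)=V(y)$. Write
$v_0=\int_0^\infty V(y)^2\,dy/y$. Define
\begin{align}
 A_\Pi(t;Y)&=\sum_{m\ge1}\frac{\lambda_\Pi(m)}{m^{1/2+it}}V(m/Y),
     \label{eq:A}\\
 S_F(t)&=\sum_\rho F(\rho)\,X^{\rho-1/2-it}\,e^{(\rho-1/2-it)^2}.
     \label{eq:S}
\end{align}
We write $S_\Pi$ when $F(s)=L(s,\Pi)$. Fix a nonnegative
$W\in C_c^\infty((1,2))$ of integral one.

\begin{theorem}[Mixed moment]\label{thm:moment}
Let $\Pi,\Pi'\in\cA_d$, put $\kappa=\kappa(\Pi)$ and $r=r_\pi(\Pi)$, and
assume $\kappa(\Pi')\le\kappa$. Let $\delta=1$ if $\Pi'\simeq\Pi$ and
$\delta=0$ otherwise. Then
\begin{equation}\label{eq:moment}
\begin{split}
 &\frac1T\int W(t/T)\,S_{\Pi'}(t)\,\ol{A_\Pi(t;X)}\,dt\\
 &\qquad=\left\{\delta\Big(n-\frac{dr}\kappa\Big)+o(1)\right\}
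        c_\Pi v_0(\log X)^{\kappa-1}\cL .
\end{split}
\end{equation}
Moreover,
\begin{equation}\label{eq:Ssquare}
 \int_T^{2T}|S_{\Pi'}(t)|^2\,dt\ll T\cL^{\kappa+1}.
\end{equation}
\end{theorem}

\begin{remark}
If $r>0$, then $S_\Pi$ vanishes identically, so the coefficient in
\eqref{eq:moment} must be zero. The possible values of $(n,d,r,\kappa)$
are then $(1,1,1,1)$, $(2,2,1,1)$, $(1,2,1,2)$ and $(1,2,2,4)$, and each
gives $n=dr/\kappa$. The proof does not use this observation, so it
checks the constants.
\end{remark}

\section{The arithmetic sums}\label{sec:arith}

Throughout this section $\Pi,\Pi',\kappa,r$ are as in
Theorem~\ref{thm:moment}. Write $\lambda=\lambda_\Pi$,
$\lambda'=\lambda_{\Pi'}$, and
\[
 b(m)=\sum_{uv=m}\Lambda(u)a_\pi(u)\lambda'(v),\qquad
 B(m)=\sum_{uv=m}\Lambda(u)|a_\pi(u)|^2|\lambda'(v)|^2.
\]
Put $M(x)=x(\log2x)^{\kappa-1}$. We say that a sequence $g$ has
\emph{mean} $c$ if $\sum_{m\le x}g(m)=(c+o(1))M(x)$.

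\subsection{Rankin--Selberg estimates}

For a finite set $\mathcal S$ of primes, factor
$m=m_{\mathcal S}m^{\mathcal S}$, where $m_{\mathcal S}$ is composed of
primes in $\mathcal S$ and $m^{\mathcal S}$ is prime to them.

\begin{lemma}\label{lem:means}
Let $\Pi_1,\Pi_2\in\{\Pi,\Pi'\}$, let $\chi$ be a primitive Dirichlet
character, and let $\mathcal S$ contain the primes ramified in any of
the three. If $\phi(j)\ll j^{1/2}$, then the sequence
\[
 \phi(m_{\mathcal S})\,\lambda_{\Pi_1}(m^{\mathcal S})
 \ol{\lambda_{\Pi_2}(m^{\mathcal S})}\,\chi(m^{\mathcal S})
\]
has mean $c\sum_{j=j_{\mathcal S}}\phi(j)/j$, where $c$ does not depend
on $\phi$. One has $c=0$ unless $\Pi_1\otimes\chi\simeq\Pi_2$, and $c>0$
if $\Pi_1=\Pi_2=\Pi$ and $\chi=1$.
\end{lemma}

\begin{proof}
First restrict to $m_{\mathcal S}=1$. The Dirichlet series is the partial
Rankin--Selberg function
$L^{\mathcal S}(s,(\Pi_1\otimes\chi)\times\wt\Pi_2)$, divided when $d=2$
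by a Dirichlet $L$-function at $2s$. In $\Rea s\ge3/4$ it has polynomial
growth. Since the central characters have finite order, its only
possible pole there is at $1$, of order
$\sum_\tau r_\tau(\Pi_1\otimes\chi)r_\tau(\Pi_2)$. By Cauchy--Schwarz and
the equality of the degrees, this order is at most $\kappa$, and equality
requires $\Pi_1\otimes\chi\simeq\Pi_2$.

The usual contour shift evaluates the partial sum as $xP(\log x)$ with a
power saving, where $\deg P$ is one less than the order of the pole. The
smoothing is removed by positivity in the diagonal case, and then by
Cauchy--Schwarz in general. This gives the mean $c$. To finish, sum over
$j=m_{\mathcal S}$ and use dominated convergence, with
$M(x/j)\le M(x)/j$ for $j\le x$.
\end{proof}

In particular \eqref{eq:cPi} holds, and $|\lambda'|^2$ has a mean
$c'\ge0$.

\begin{lemma}\label{lem:bounds}
Put $\beta(p)=(\log p)a_\pi(p)\ol{\lambda(p)}$. Then
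\begin{gather}
 \sum_{m\le x}\Lambda(m)|a_\pi(m)|^2\ll x,\qquad
 \sum_{p\le x}|\beta(p)|\ll x,\label{eq:primebound}\\
 \sum_{p\le x}\frac{\beta(p)}p=r\log x+o(\log x),\label{eq:mertens}\\
 |b(m)|^2\le B(m)\log m,\qquad
 \sum_{m\le x}B(m)\ll M(x)\log2x.\label{eq:bbound}
\end{gather}
Uniformly in the prime power $p^\nu$,
\begin{equation}\label{eq:multiples}
 \sum_{m\le x,\ p^\nu\mid m}\big(|\lambda(m)|^2+|\lambda'(m)|^2\big)
 \ll p^{-3\nu/4}M(x).
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{eq:primebound} holds for every unitary cuspidal
representation; see \cite[Lemma 5.2]{LY} and \cite[Lemma 3.1]{Ye}. Apply
it also to the constituents of $\Pi$. Cauchy--Schwarz then gives the
second bound.

Let $\tau$ be a constituent of $\Pi$. The function
$L(s,\pi\times\wt\tau)$ has a simple pole at $1$ if $\pi\simeq\tau$.
Otherwise it is finite and nonzero there \cite{Shahidi}. The finitely
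many ramified local series converge at $1$. Consequently, as $s\to1^+$,
\[
 \sum_m\frac{\Lambda(m)a_\pi(m)\ol{a_\tau(m)}}{m^s}
 =\frac{\mathbf1_{\pi\simeq\tau}}{s-1}+O(1),
\]
and likewise for the pairs $(\pi,\pi)$ and $(\tau,\tau)$. Apply
Karamata's Tauberian theorem to the four nonnegative sequences
$\Lambda(m)|a_\pi(m)+i^ka_\tau(m)|^2/m$ and polarize. This gives
\[
 \sum_{m\le x}\frac{\Lambda(m)a_\pi(m)\ol{a_\tau(m)}}m
 =\mathbf1_{\pi\simeq\tau}\log x+o(\log x).
\]
The terms $m=p^\nu$ with $\nu\ge2$ contribute at most
\[
 \Big(\sum_m\frac{\Lambda(m)|a_\pi(m)|^2}{m^{5/4}}\Big)^{1/2}
 \Big(\sum_{p,\ \nu\ge2}\frac{4p^{7\nu/32}\log p}{p^{3\nu/4}}\Big)^{1/2}
 <\infty.
\]
Summing over the constituents proves \eqref{eq:mertens}. A version with
a sharper error term is given in \cite[Section 6.2]{Ye}.

The first assertion of \eqref{eq:bbound} is Cauchy--Schwarz with
$\sum_{u\mid m}\Lambda(u)=\log m$. The second follows from
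$\sum_{m\le x}B(m)\ll x\sum_{v\le x}|\lambda'(v)|^2/v$. For
\eqref{eq:multiples}, separate the exact power of $p$ in $m$ and use
multiplicativity and \eqref{eq:KS}.
\end{proof}

\subsection{The diagonal terms}

\begin{lemma}\label{lem:diagonal}
Fix positive integers $q_1,q_2$. The sequence
$g(\ell)=\lambda'(q_2\ell)\ol{\lambda(q_1\ell)}$ has a mean $c$, which is
zero if $\Pi'\not\simeq\Pi$. Moreover,
\begin{equation}\label{eq:diagonal}
 \sum_{\ell\le x}b(q_2\ell)\ol{\lambda(q_1\ell)}
 =\Big(\frac{rc}\kappa+o(1)\Big)x(\log x)^\kappa .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is Lemma~\ref{lem:means}, with the prime divisors of
$q_1q_2$ included in $\mathcal S$. Expand the left side of
\eqref{eq:diagonal} as
\[
 \sum_{\ell\le x}\ \sum_{uv=q_2\ell}
    \Lambda(u)a_\pi(u)\lambda'(v)\ol{\lambda(q_1\ell)}.
\]
Call a term regular if $u$ is a prime $p$ with $p\nmid q_1q_2$ and
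$p^2\nmid\ell$. For fixed $\ell$, the sum of $\Lambda(u)$ over the other
terms is at most
\[
 O(1)+2\sum_{p^\nu\mid\ell,\ \nu\ge2}\log p.
\]
By \eqref{eq:multiples}, the sum of this quantity against
$|\lambda(q_1\ell)|^2$ is $O(M(x))$. Cauchy--Schwarz and
\eqref{eq:bbound} now bound all nonregular terms by
$O(M(x)\sqrt{\log x})$.

In a regular term write $\ell=pj$. These terms sum to
\[
 \sum_{p\le x,\ p\nmid q_1q_2}\beta(p)\sum_{j\le x/p,\ p\nmid j}g(j).
\]
By \eqref{eq:multiples}, the terms with $p\mid j$ would add
$O(p^{-7/4}M(x))$ to the inner sum. Both coprimality conditions can
therefore be dropped at a total cost $O(M(x))$.

Given $\eps>0$, we have for all $y\ge1$
\[
 \Big|\sum_{j\le y}g(j)-cy(\log y)^{\kappa-1}\Big|
 \le\eps M(y)+O_\eps(1).
\]
By \eqref{eq:primebound}, this error contributes
$O(\eps M(x)\log x)+O_\eps(x)$. The main term contributes
\[
 cx\sum_{p\le x}\frac{\beta(p)}p\Big(\log\frac xp\Big)^{\kappa-1}
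 =\Big(\frac{rc}\kappa+o(1)\Big)x(\log x)^\kappa,
\]
by \eqref{eq:mertens} and partial summation. Let $\eps\to0$.
\end{proof}

\subsection{The shifted terms in degree two}

We need many primes at which $|\lambda'(p)|$ stays on one side of $1$.
The use of higher moments for this purpose goes back to \cite{EMS}.

\begin{lemma}\label{lem:size}
Let $d=2$. There are a positive number $z\ne1$ and a set $\mathcal P$ of
primes, with $\sum_{p\in\mathcal P}1/p=\infty$, such that
\begin{equation}\label{eq:size}
 (z^{-1}-1)|\lambda'(p)|^2\le z-z^2\qquad(p\in\mathcal P).
\end{equation}
\end{lemma}

\begin{proof}
The condition means $|\lambda'(p)|\le z$ if $z<1$, and
$|\lambda'(p)|\ge z$ if $z>1$. For $\Pi'=\chi_1\boxplus\chi_2$, take
$z=2$ and the primes $p\equiv1\pmod{N_{\Pi'}}$.

Let $\Pi'$ be cuspidal. At unramified primes,
$y_p=|\lambda'(p)|^2-1$ is the coefficient of the adjoint lift. This lift
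and the symmetric cube are isobaric sums of unitary cuspidal
representations \cite{GJ,KSh}. With $\Xi=\log(1/(s-1))$ and $s\to1^+$,
we have
\begin{equation}\label{eq:three}
 \sum_p\frac{y_p}{p^s}=O(1),\qquad
 \sum_p\frac{y_p^2}{p^s}\ge\Xi-O(1),\qquad
 \sum_p\frac{|y_p|^3}{p^s}\ll\Xi.
\end{equation}
The first estimate follows from the simple pole of
$L(s,\Pi'\times\wt\Pi')$, and the second from the pole of the
Rankin--Selberg square of the adjoint lift. In both cases the higher
prime powers contribute $O(1)$, because $4\cdot7/64<1/2$. For the third,
use
\[
 |y_p|^3\ll1+|\lambda'(p)|^2+|\lambda_{\operatorname{Sym}^3\Pi'}(p)|^2
\]
and the nonnegativity of the coefficients in the logarithm of a
Rankin--Selberg square.

Suppose that for every $z<1$ the primes with $|\lambda'(p)|\le z$ have a
convergent reciprocal sum. Since $y_p\ge-1$, the negative terms in the
first sum of \eqref{eq:three} then total $o(\Xi)$. Hence
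$\sum|y_p|p^{-s}=o(\Xi)$. Cauchy--Schwarz and the third estimate give
$\sum y_p^2p^{-s}=o(\Xi)$, contrary to the second.
\end{proof}

\begin{proposition}[Shifted sums]\label{prop:shifted}
Let $d=2$. For fixed positive integers $q_1,q_2$ and a fixed integer
$h\ne0$,
\[
 \sum_{\substack{m\le x\\q_2k-q_1m=h}}|\lambda'(m)\lambda(k)|=o(M(x)),
 \qquad
 \sum_{\substack{m\le x\\q_2k-q_1m=h}}|b(m)\lambda(k)|=o(M(x)\log x).
\]
\end{proposition}

\begin{proof}
Take $z$ and $\mathcal P$ from Lemma~\ref{lem:size}. Let
$P\subset\mathcal P$ be a finite set of primes not dividing
$hq_1q_2N_\Pi N_{\Pi'}$. Implied constants in this proof are independent
of $P$. Put
\[
 \nu(m)=\#\{p\in P:p\mid m\},\qquad
 \nu^*(k)=\#\{p\in P:q_2k\equiv h\bmod p\}.
\]
Every pair in our sums has $\nu(m)=\nu^*(k)$, and $k\le2q_1x$ when $x$ is
large. For $f=\lambda'$ or $f=b$, Cauchy--Schwarz gives
\begin{equation}\label{eq:weightedCS}
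 \Big(\sum_{\substack{m\le x\\q_2k-q_1m=h}}|f(m)\lambda(k)|\Big)^2
 \le\sum_{m\le x}|f(m)|^2z^{-\nu(m)}
    \sum_{k\le2q_1x}|\lambda(k)|^2z^{\nu^*(k)}.
\end{equation}

Define
\[
 \mu_p=1-\Big(\sum_{j\ge0}\frac{|\lambda(p^j)|^2}{p^j}\Big)^{-1}
      =\frac{|\lambda(p)|^2}p+O(p^{-3/2}),
\]
where the estimate follows from \eqref{eq:KS}. Define $\mu_p'$ in the
same way from $\lambda'$. Apply Lemma~\ref{lem:means} with
$\mathcal S\supset P$, both with and without the weight $z^{-\nu}$. It
shows that $|\lambda'|^2z^{-\nu}$ has mean
\[
 C_P'=c'\prod_{p\in P}\{1+(z^{-1}-1)\mu_p'\}
 \ll\exp\Big((z-z^2)\sum_{p\in P}\frac1p\Big),
\]
where we used \eqref{eq:size}.

For the other factor, expand
\[
 z^{\nu^*(k)}=\prod_{p\in P}\Big\{1+\frac{z-1}{p-1}
       \sum_{\chi\bmod p}\chi(q_2k)\ol\chi(h)\Big\}.
\]
A term containing a nonprincipal character twists $|\lambda(k)|^2$ by a
primitive character ramified at a prime of $P$. Since $\Pi$ is unramified
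there, it is not isomorphic to its twist. Lemma~\ref{lem:means} gives
such a term mean zero. The principal character modulo $p$ is the
indicator of $p\nmid k$. Therefore $|\lambda|^2z^{\nu^*}$ has mean
\[
 C_P=c_\Pi\prod_{p\in P}\Big\{1+\frac{(z-1)(1-\mu_p)}{p-1}\Big\}
 \ll\exp\Big((z-1)\sum_{p\in P}\frac1p\Big).
\]
Multiplying the two estimates, we obtain
\begin{equation}\label{eq:saving}
 C_PC_P'\ll\exp\Big(-(1-z)^2\sum_{p\in P}\frac1p\Big).
\end{equation}
The right side can be made arbitrarily small. Letting $x\to\infty$ in
\eqref{eq:weightedCS} and then enlarging $P$ proves the first assertion.

If $u$ is a prime power, then
$z^{-\nu(uv)}\le\max(1,z^{-1})z^{-\nu(v)}$. Hence \eqref{eq:bbound},
\eqref{eq:primebound} and partial summation give, for fixed $P$,
\[
 \sum_{m\le x}|b(m)|^2z^{-\nu(m)}
 \ll x\log x\sum_{v\le x}\frac{|\lambda'(v)|^2z^{-\nu(v)}}v
 \ll(C_P'+o(1))M(x)(\log x)^2.
\]
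The second assertion follows from \eqref{eq:weightedCS} and
\eqref{eq:saving} in the same way.
\end{proof}

\section{Reduction of the zero sum}

For $\Pi\in\cA_d$, write the functional equation as
$L(s,\Pi)=H_\Pi(s)L(1-s,\wt\Pi)$, and put $Q_\Pi(t)=N_\Pi(t/2\pi)^d$.
We have $|H_\Pi(1/2+it)|=1$. For large $t$, bounded $\Rea w$, and
$|w|\le t^{1/4}$, Stirling's formula gives
\begin{align}
 H_\Pi(\tfrac12+it+w)&=H_\Pi(\tfrac12+it)\,Q_\Pi(t)^{-w}
       \Big\{1+O\Big(\frac{1+|w|^2}t\Big)\Big\},\label{eq:stirling1}\\
 H_\Pi(\tfrac12+it)&=\epsilon_\Pi\,N_\Pi^{-it}
       \Big(\frac t{2\pi e}\Big)^{-idt}\{1+O(t^{-1})\},\label{eq:stirling2}
\end{align}
with a constant $\epsilon_\Pi$ of modulus one. In \eqref{eq:stirling2} we
use that the gamma shifts of $\Pi$ have a real sum, which holds because
its central character has finite order. In the same range, with
$s=1/2+it+w$ and $\wt G(s)=L(s,\wt\pi)$,
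\begin{equation}\label{eq:logFE}
 -\frac{G'}G(s)=\frac{\wt G'}{\wt G}(1-s)+\Omega(t)
      +O\Big(\frac{1+|w|}t\Big),\qquad
 \Omega(t)=\log N_\pi+n\log\frac t{2\pi}.
\end{equation}
Set $X_\Pi(t)=Q_\Pi(t)/X$. Since $X^2=T^d$,
\begin{equation}\label{eq:duallength}
 X_\Pi(t)=XN_\Pi\Big(\frac t{2\pi T}\Big)^d.
\end{equation}
Let $D(t;Y)$ be the series \eqref{eq:A} with $\lambda_\Pi$ replaced by
the sequence $b$ of Section~\ref{sec:arith}.

\begin{proposition}\label{prop:reduction}
Uniformly for $T\le t\le2T$,
\begin{equation}\label{eq:blockFE}
 A_\Pi(t;X)=H_\Pi(\tfrac12+it)\,\ol{A_\Pi(t;X_\Pi(t))}+O(T^{-1/4})
\end{equation}
and
\begin{equation}\label{eq:reduction}
 S_{\Pi'}(t)=\Omega(t)A_{\Pi'}(t;X)-D(t;X)
   -H_{\Pi'}(\tfrac12+it)\,\ol{D(t;X_{\Pi'}(t))}+O(T^{-1/4}).
\end{equation}
\end{proposition}

\begin{proof}
Write $s=1/2+it+w$. Choose $c\in(1/2,3/4]$ so that $G'/G$ has no pole on
$\Rea s=1/2-c$. On the lines $\Rea w=\pm c$, the factor $e^{w^2}$ makes
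the range $|w|>t^{1/4}$ negligible in every integral below. For the same
reason, a pole at a fixed point $s$ contributes $O(e^{-t^2/2})$.

By Mellin inversion,
\begin{equation}\label{eq:mellin}
 A_\Pi(t;X)=\frac1{2\pi i}\int_{(c)}L(s,\Pi)X^we^{w^2}\,dw.
\end{equation}
Move the line to $\Rea w=-c$ and apply the functional equation. The dual
Dirichlet series converges absolutely there, and
\begin{equation}\label{eq:leftsize}
 |H_\Pi(s)X^w|\ll X_\Pi(t)^c\ll T^{3/4}.
\end{equation}
Thus the error in \eqref{eq:stirling1} contributes $O(T^{-1/4})$.
Termwise integration of the main term, with $V(1/y)=V(y)$, gives
\eqref{eq:blockFE}.

Next, the residue theorem gives
\[
 S_{\Pi'}(t)=\frac1{2\pi i}\Big(\int_{(c)}-\int_{(-c)}\Big)
       \frac{G'}G(s)L(s,\Pi')X^we^{w^2}\,dw+O(e^{-t^2/2}).
\]
The error accounts for the finitely many poles in the strip other than
the zeros $\rho$. The horizontal sides are sent to infinity through
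heights at which $G'/G(s)\ll\log^2|s|$.

The integral on the right line is $-D(t;X)$. On the left line insert
\eqref{eq:logFE}. Its error contributes $O(T^{-1/4})$, by
\eqref{eq:leftsize} for $\Pi'$. The term $\Omega(t)$ gives
$\Omega(t)A_{\Pi'}(t;X)$ when the line is moved back to the right. In the
remaining term,
\[
 \frac{\wt G'}{\wt G}(1-s)L(s,\Pi')
 =-H_{\Pi'}(s)\sum_m\frac{\ol{b(m)}}{m^{1-s}}.
\]
The calculation that gave \eqref{eq:blockFE} now gives the third term of
\eqref{eq:reduction}.
\end{proof}

All the mean values that we need have the following form.

\begin{lemma}\label{lem:meanvalue}
Let $q_1,q_2$ be coprime positive integers, let
$W_0\in C_c^\infty((0,\infty))$, and let $\alpha_1,\alpha_2$ be smooth
positive functions on $(0,\infty)$. Suppose that
\[
 \sum_{m\le x}|f_i(m)|^2\ll x(\log2x)^{e_i},\qquad e_i\ge0\quad(i=1,2),
\]
and put $e_0=(e_1+e_2)/2$. Let
\[
 I=\frac1T\int W_0(t/T)\Big(\frac{q_2}{q_1}\Big)^{it}
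   \sum_m\frac{f_1(m)}{m^{1/2+it}}V\Big(\frac m{X\alpha_1(t/T)}\Big)
   \sum_k\frac{\ol{f_2(k)}}{k^{1/2-it}}V\Big(\frac k{X\alpha_2(t/T)}\Big)dt.
\]
Then $I\ll\cL^{e_0}$. Suppose also that
\[
 \sum_{\ell\le x}f_1(q_2\ell)\ol{f_2(q_1\ell)}=(c+o(1))x(\log x)^{e_0},
\]
and, if $d=2$, that for each fixed $h\ne0$,
\[
 \sum_{m\le x,\ q_2k-q_1m=h}|f_1(m)f_2(k)|=o\big(x(\log x)^{e_0}\big).
\]
Then
\begin{equation}\label{eq:meanvalue}
 \frac I{(\log X)^{e_0}}\longrightarrow
 \frac c{\sqrt{q_1q_2}}\int W_0(y)\int_0^\infty
   V\Big(\frac{q_2x}{\alpha_1(y)}\Big)V\Big(\frac{q_1x}{\alpha_2(y)}\Big)
   \frac{dx}x\,dy.
\end{equation}
\end{lemma}

\begin{proof}
Expanding the product gives
\[
 I=\sum_{m,k}\frac{f_1(m)\ol{f_2(k)}}{\sqrt{mk}}\,
     K\Big(\frac mX,\frac kX,T\log\frac{q_2k}{q_1m}\Big),
\]
where
\[
 K(x,x',\xi)=\int W_0(y)V\Big(\frac x{\alpha_1(y)}\Big)
                 V\Big(\frac{x'}{\alpha_2(y)}\Big)e^{iy\xi}\,dy.
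\]
Put $\omega(x)=(x+x^{-1})^{-1}$. The decay of $V$ and two integrations by
parts give $K\ll\omega(x)^6\omega(x')^6(1+|\xi|)^{-2}$. For
$h=q_2k-q_1m$,
\[
 T\Big|\log\frac{q_2k}{q_1m}\Big|\ge\frac{T|h|}{q_1m+q_2k}
 \gg\frac TX\,|h|\,\omega(m/X)\omega(k/X).
\]
The terms with $h=0$ are therefore $O(R_0)$, and those with a given
$h\ne0$ are $O((X/T)^2h^{-2}R_h)$, where
\[
 R_h=\sum_{q_2k-q_1m=h}\frac{|f_1(m)f_2(k)|}{\sqrt{mk}}\,
          \omega(m/X)^4\omega(k/X)^4.
\]
In this sum each of $m,k$ determines the other. Cauchy--Schwarz thus
gives $R_h\ll\cL^{e_0}$ uniformly in $h$. Since $X\le T$, this proves the
upper bound.

For $d=1$ we have $(X/T)^2=1/T$, so the terms with $h\ne0$ are
negligible. Let $d=2$, and fix $h\ne0$ and $Y\ge2$. By Cauchy--Schwarz,
the part of $R_h$ in which $m$ or $k$ lies outside $[X/Y,XY]$ is
$O(Y^{-1}\cL^{e_0})$. The rest is $o(\cL^{e_0})$ by hypothesis. Hence
$R_h=o(\cL^{e_0})$, and dominated convergence shows that all terms with
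$h\ne0$ together are $o(\cL^{e_0})$.

The terms with $h=0$ have $m=q_2\ell$ and $k=q_1\ell$. Partial summation
in $\ell$ gives \eqref{eq:meanvalue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
In Lemma~\ref{lem:meanvalue}, the sequences $\lambda$ and $\lambda'$ have
exponent $\kappa-1$. By \eqref{eq:bbound}, the sequence $b$ has exponent
$\kappa+1$. The dual lengths have the required form by
\eqref{eq:duallength}. Taking $W_0\ge\mathbf1_{[1,2]}$, we see that each
series $A$ in Proposition~\ref{prop:reduction} has mean square
$O(\cL^{\kappa-1})$ on $[T,2T]$, and each series $D$ has mean square
$O(\cL^{\kappa+1})$. This proves \eqref{eq:Ssquare}. It also shows that
the errors in \eqref{eq:stirling2}, \eqref{eq:blockFE} and
\eqref{eq:reduction} contribute $o(1)$ to \eqref{eq:moment}.

We evaluate the three terms of \eqref{eq:reduction} against
$\ol{A_\Pi(t;X)}$. In each case Lemma~\ref{lem:diagonal} and
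Proposition~\ref{prop:shifted} supply the hypotheses of
Lemma~\ref{lem:meanvalue}.

For the first term, $\Omega(t)=n\cL+O(1)$. With
$(f_1,f_2)=(\lambda',\lambda)$ and $q_1=q_2=1$, its contribution is
\[
 \delta nc_\Pi v_0(\log X)^{\kappa-1}\cL+o(\cL^\kappa).
\]
For the second, take $(f_1,f_2)=(b,\lambda)$ and $q_1=q_2=1$. Its
contribution is
\begin{equation}\label{eq:second}
 -\delta\frac r\kappa\,c_\Pi v_0(\log X)^\kappa+o(\cL^\kappa).
\end{equation}

In the third term, replace $A_\Pi(t;X)$ by the right side of
\eqref{eq:blockFE}. The two gamma factors have the same degree, so the
factors $(t/2\pi e)^{\pm idt}$ from \eqref{eq:stirling2} cancel. Up to
$o(1)$, the complex conjugate of this contribution is
\[
 -\frac{\epsilon_\Pi\ol{\epsilon_{\Pi'}}}T\int W(t/T)
   \Big(\frac{N_{\Pi'}}{N_\Pi}\Big)^{it}
   D(t;X_{\Pi'}(t))\,\ol{A_\Pi(t;X_\Pi(t))}\,dt.
\]
Apply Lemma~\ref{lem:meanvalue} with $q_2/q_1=N_{\Pi'}/N_\Pi$. If
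$\Pi'\not\simeq\Pi$, the diagonal constant is zero. If $\Pi'\simeq\Pi$,
then $\epsilon_\Pi\ol{\epsilon_{\Pi'}}=1$, $q_1=q_2=1$ and
$\alpha_1=\alpha_2$, so the double integral in \eqref{eq:meanvalue} is
$v_0$. In both cases we obtain \eqref{eq:second} again. Adding the three
contributions and using $2\log X=d\cL$ proves \eqref{eq:moment}.
\end{proof}

\section{Established analytic inputs and the count of zeros}

\subsection{Admissible exponents}

Suppose that, for some $k>2$ and $1\le a<k/2$, and for every $\eps>0$,
\begin{equation}\label{eq:highmoment}
 \int_0^T|L(\tfrac12+it,\Pi)|^k\,dt\ll T^{a+\eps}.
\end{equation}
H\"older's inequality bounds the integral in \eqref{eq:admissible} by
$|E|^{1-2/k}T^{2a/k+o(1)}$. Thus $\theta=(k-2a)/(k-2)$ is admissible.
Similarly, a bound
\begin{equation}\label{eq:subconvex}
 L(\tfrac12+it,\Pi)\ll(1+|t|)^{\mu+\eps}
\end{equation}
with $0\le\mu<1/2$ makes $\theta=1-2\mu$ admissible. We use the following
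known cases.

For a Dirichlet character, \eqref{eq:highmoment} holds with $(k,a)=(4,1)$
\cite[Chapter 10]{Mont}, which gives $\theta=1$. It also holds with
$(k,a)=(12,2)$, by Heath-Brown \cite{HB} and Meurman \cite{Meurman}.
Cauchy--Schwarz then gives $(k,a)=(6,2)$ for $\chi_1\boxplus\chi_2$.
Jutila \cite[Chapter 4]{Jutila} proved the case $(k,a)=(6,2)$ for
holomorphic cusp forms of level one. In these two cases $\theta=1/2$.

The bound \eqref{eq:subconvex} holds with $\mu=1/3$ for holomorphic
newforms of any level and nebentypus, by Booker, Milinovich and Ng
\cite{BMN}, and for Maass newforms of weight zero, by Aggarwal
\cite{Agg}. This gives $\theta=1/3$. Michel and Venkatesh \cite{MV}
proved \eqref{eq:subconvex} with some $\mu<1/2$ for every unitary
cuspidal representation of $\GL_2$. These results establish the
assertions about admissible exponents in Theorem~\ref{thm:main}.

\subsection{From the mixed moment to distinct zeros}

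\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $r_\pi(\Pi_j)>0$, then $L(\rho,\Pi_j)=0$ for every $\rho$. Deleting
these terms from $F$ changes none of the values $F(\rho)$, and at least
one term remains. We may therefore assume that $r_\pi(\Pi_j)=0$ for all
$j$. Order the terms so that $\Pi=\Pi_1$ has the largest value $\kappa$
of $\kappa(\Pi_j)$. Apply Theorem~\ref{thm:moment} with each
$\Pi'=\Pi_j$. Only $j=1$ has a main term, and $c_1n\ne0$. Hence
\begin{equation}\label{eq:lower}
 \Big|\int W(t/T)S_F(t)\ol{A_\Pi(t;X)}\,dt\Big|\gg T\cL^\kappa,
 \qquad\int_T^{2T}|S_F(t)|^2\,dt\ll T\cL^{\kappa+1}.
\end{equation}

Let $E$ be the set of $t\in[T,2T]$ within distance $\cL$ of the ordinate
of a zero counted by $\cN_{\pi,F}(T)$. Suppose that $W(t/T)\ne0$ and
$t\notin E$. For large $T$, every zero with $F(\rho)\ne0$ then has
$|\gamma-t|>\cL$. By the convexity bound, its term in \eqref{eq:S} is
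\[
 \ll(2+|\gamma|)^2X^{1/2}e^{-(\gamma-t)^2}.
\]
The local bound for the number of zeros gives $S_F(t)\ll T^{-10}$. We may
thus restrict the first integral in \eqref{eq:lower} to $E$.
Cauchy--Schwarz yields
\begin{equation}\label{eq:mass}
 \int_E|A_\Pi(t;X)|^2\,dt\gg T\cL^{\kappa-1}\ge T.
\end{equation}

Move the contour in \eqref{eq:mellin} to $\Rea w=0$ and apply
Cauchy--Schwarz. For $T\le t\le2T$ this gives
\[
 |A_\Pi(t;X)|^2\ll\int_{|y|\le\cL}|L(\tfrac12+it+iy,\Pi)|^2e^{-y^2}\,dy
       +T^{-10}.
\]
Let $E'\subset[0,3T]$ be the $\cL$-neighborhood of $E$. By
\eqref{eq:mass},
\[
 \int_{E'}|L(\tfrac12+it,\Pi)|^2\,dt\gg T.
\]
Admissibility now forces $|E'|>T^{\theta-\eps/2}$ for large $T$. On the
other hand, $|E'|\le4\cL\,\cN_{\pi,F}(T)$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
Take $F(s)=L(s,\Pi)$. The hypothesis gives $\cN_{\pi,F}(T)=0$ for large
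$T$, so Theorem~\ref{thm:main} forces $r_\pi(\Pi)>0$. If $\Pi$ is
cuspidal, this means $\pi\simeq\Pi$.
\end{proof}

\section{Examples and limitations}\label{sec:scope}

\subsection{Three examples}

Let $f$ be a holomorphic newform. Theorem~\ref{thm:main} shows that
$L(s,f)$ is nonzero at $T^{1/3-\eps}$ or more of the zeros with
$T<\gamma\le2T$ of any Dirichlet $L$-function, or of the $L$-function of
any other newform. The same holds for any cuspidal symmetric power
$\operatorname{Sym}^kf$ with $k\ge2$. At level one the exponent is
$1/2-\eps$.

Next take $F(s)=L(s,\chi_1)L(s,\chi_2)$, and let $\pi$ be different from
$\chi_1$ and $\chi_2$. Then $L(s,\pi)$ has at least $T^{1/2-\eps}$
distinct zeros in this range at which neither Dirichlet $L$-function
vanishes. A nonvanishing theorem for linear combinations of the two
functions does not imply this simultaneous statement.

Finally, let $E(s,Q)$ be the Epstein zeta function of a positive definite
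integral binary form $Q$ of fundamental discriminant and class number
$h>1$. Up to a constant factor,
\[
 E(s,Q)=\sum_\psi\ol\psi(\mathcal C)L(s,\psi),
\]
where $\psi$ runs over the class group characters and $\mathcal C$ is the
class of $Q$. For real $\psi$, the function $L(s,\psi)$ is a product of
two Dirichlet $L$-functions. Otherwise it is the $L$-function of a
newform of weight one. After $\psi$ is grouped with $\ol\psi$, distinct
terms have no common constituent.

The trivial character has a nonzero coefficient. So does some other term,
since otherwise $\sum_\psi\psi(\mathcal C)$ would equal $1$, whereas it
equals $0$ or $h$. No $\pi$ can therefore occur in every term. It follows
that $E(s,Q)$ is nonzero at $T^{1/3-\eps}$ or more of the zeros in this
range of every cuspidal $L$-function over $\Q$, including $\zeta(s)$.

\subsection{Scope of the method}

The exponent $\theta$ enters only through \eqref{eq:admissible}. The
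Lindel\"of hypothesis for the functions $L(s,\Pi_j)$ would give
$\theta=1$ in degree two, with no further assumption on $\pi$. Even then
the argument finds only one zero in each of the intervals that it
selects. It does not reach the expected order $T\log T$.

The restriction on $d$ enters in Lemma~\ref{lem:meanvalue}. Shifts $h$ up
to about $X/T=T^{d/2-1}$ contribute there. For $d=2$ they are effectively
bounded, and the qualitative saving in Proposition~\ref{prop:shifted} is
enough. For $d\ge3$ one would need a power saving in the sum over $h$,
which our estimate by absolute values does not provide. Banks's question
for functions of degree at least three is not settled here.

\end{document}
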